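\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Tautological cycles on powers of a hypersurface]
{Tautological cycles on powers of a hypersurface modulo algebraic equivalence}
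\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a very general complex hypersurface of dimension $n$ and degree $d$.
We prove that for $m\le d-n$ the diagonals and the hyperplane classes of $X^m$
satisfy only the obvious relations, even modulo algebraic equivalence. This extends
the theorems of Ceresa and Voisin on plane curves to all dimensions. We also
determine which modified diagonals of $X$ are algebraically trivial.
\end{abstract}
\maketitle

\bigskip

\centerline{\sc Introduction}

\medskip

Let $X\subset\PP^{n+1}$ be a smooth complex hypersurface of degree $d$ and dimension
$n\ge1$, with hyperplane class $h$. The {\it tautological ring} $R(X^m)$ is the
$\Q$-subalgebra of the Chow ring of $X^m$ generated by the pull-backs $h_i$ of $h$
and by the diagonals $\De_{ij}=\De_{ji}$. It contains many homologically trivial
classes. The best known are the {\it modified diagonals} of Gross--Schoen \cite{GS}
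and O'Grady \cite{OG},
$$\Ga^m(X)=\sum_{\emptyset\ne B\subset\{1,\ldots,m\}}(-1)^{m-|B|}\,
\de_B\cdot\prod_{j\notin B}o_j,$$
which are homologically trivial for $m>\max(n,2)$.
Here $\de_B$ is the class of the locus where the points indexed by $B$ coincide, and
$o=h^n/d$. Modulo algebraic equivalence one can replace $o$ by any point.

We consider the problem of deciding which tautological classes are algebraically
trivial when $X$ is very general. For plane quartics $\Ga^3(X)$ is algebraically
nontrivial by Ceresa's theorem \cite{C}. For plane curves of degree $d$, Voisin
\cite{V2}, building on the work of Ikeda \cite{I}, proved the same for $\Ga^{d-1}(X)$,
and this is optimal by \cite{CG}. (These results are stated on the Jacobian; see
\cite{V3} for the translation, and \cite{SS} for another approach to $\Ga^3$.)
In higher dimension the known results mostly give relations: the small diagonal is
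decomposed in \cite{BV} for K3 surfaces, in \cite{V1} for Calabi--Yau hypersurfaces,
and by Fu \cite{Fu} in $X^{d-n+1}$ for all $d\ge n+2$. In the other direction,
$\Ga^3(X)$ is nonzero modulo {\it rational} equivalence for a very general surface of
degree $\ge7$ (see \cite{FLV}, \S4). We know of no earlier result for $n\ge2$ showing
that a homologically trivial tautological class is not algebraically trivial.
For even $n$ the variety $X^m$ has no odd cohomology, so, as in the examples of Nori
\cite{N}, the Abel--Jacobi map cannot detect such a class.

The following relations hold on every $X$ (the indices $i,j,k$ are distinct):
\begin{equation}\label{rel-eq}
\begin{gathered}
h_i^{n+1}=0,\qquad \De_{ij}h_i=\frac1d\sum_{a=1}^nh_i^ah_j^{n+1-a},\\
\De_{ij}^2=\frac{\chi_{\rm top}(X)}{d^2}\,h_i^nh_j^n,\qquad
\De_{ij}\De_{jk}=\De_{ij}\De_{ik}.
\end{gathered}
\end{equation}
For a partition $P$ of the set $\{1,\ldots,m\}$ put $\de_P=\prod_{B\in P}\de_B$.
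A {\it standard monomial} is a product
$$\de_P\cdot\prod_{\{j\}\in P}h_j^{a_j},\qquad 0\le a_j\le n,$$
in which hyperplane classes occur only at the singletons of $P$.

\begin{thm}\label{main-thm}
Let $X$ be very general and let $m\le d-n$. Then the standard monomials on $X^m$
are linearly independent over $\Q$ modulo algebraic equivalence. Hence rational and
algebraic equivalence agree on $R(X^m)$, and \eqref{rel-eq} is a complete set of
relations in this ring.
\end{thm}

Let $\Griff$ denote the group of homologically trivial cycles modulo algebraic
equivalence, tensored with $\Q$.

\begin{cor}\label{griff-cor}
Under the same assumptions $\dim\Griff(X^m)$ is at least the number of standard
monomials whose partition has a block of size $\ge3$. In particular,
$\Griff_n(X^3)\ne0$ for a very general hypersurface of any degree $d\ge n+3$.
\end{cor}

For the modified diagonals we obtain the answer for all $n$, $d$ and $m$.

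\begin{thm}\label{diag-thm}
(i) For a very general $X$ the class $\Ga^m(X)$ is algebraically trivial if and only
if $m>\max(n,d-n)$.

\noindent
(ii) Let $Y\subset\PP^N$ be a smooth projective variety of dimension $n+1$, and let
$X'$ be a very general member of $|\OO_Y(d)|$. Then $\Ga^m(X')$, formed with respect
to any point, is not algebraically trivial for $m\le d-n$.
\end{thm}

\noindent
{\bf Remarks.} 1. For $d\ge2n$ part (i) gives a new relation on $X^{d-n+1}$, so the
bound in Theorem \ref{main-thm} is optimal. For $d<2n$ we do not decide whether the
standard monomials remain independent in the range $d-n<m\le n$.

\noindent
2. Fu's theorem on hypersurfaces in \cite{Fu} is an alternative: either the small
diagonal of $X^{d-n+1}$ has a certain explicit decomposition, or the small diagonal of
a lower power of $X$ already decomposes. Theorem \ref{main-thm} excludes the second
case for a very general $X$.

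\medskip

We detect cycles by pairing them with classes built from absolute differential forms.
The criterion we use (Lemma \ref{crit-lem}) is a dual form of Voisin's infinitesimal
invariant \cite{V2}. In section \ref{cover-sec} we construct explicit classes
satisfying this criterion on covers of $\PP^n$ branched along hyperplanes.
In section \ref{main-sec} we degenerate $X$ so that several of these covers appear as
its limits, in different systems of coordinates. Similar degenerations are used in the
study of stable rationality (see \cite{NO}). Section \ref{van-sec} contains the
vanishing part of Theorem \ref{diag-thm}.

\medskip

\noindent{\it Notation}. Cycles have rational coefficients, and $A_q(Y)$ is the
quotient of $\CH_q(Y)$ by algebraic equivalence. A hypersurface in $\PP^{n+1}$ is
called very general if it has an equation whose coefficients are algebraically
independent over $\Q$. We write $\de_m$ for the small diagonal of $X^m$.

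\section{Preliminaries}\label{prelim-sec}

The second relation in \eqref{rel-eq} is obtained by restricting the diagonal of
$\PP^{n+1}$ to $X\times X$. The third follows from it, since $c_n(X)$ is a multiple of
$h^n$. These relations reduce every monomial in the $h_i$ and $\De_{ij}$ to standard
ones. Indeed, view the factors $\De_{ij}$ as the edges of a graph. The last relation
allows us to slide one edge along another. If the graph has a cycle, we can create a
double edge, and the third relation lowers the number of edges. If $h_i$ occurs at a
non-isolated vertex, the second relation does the same. Finally, two forests with
the same components are related by slides. The same reduction shows that
\begin{equation}\label{poly-eq}
\text{for $j\in B$ the class $\de_Bh_j$ is a polynomial in the $h_i$, $i\in B$.}
\end{equation}

Consider the orthogonal idempotent correspondences
$$\pi_a=\frac1d\,h^{n-a}\times h^a\quad(0\le a\le n),\qquad
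\pi=\De_X-\sum_{a=0}^n\pi_a.$$
Thus $\pi_a$ fixes $h^a$, while $\pi$ kills all powers of $h$ and projects the
cohomology onto $H^n_{\rm prim}(X)$. For $|B|\ge2$ let
$$\eps_B=\pi^{\otimes B}(\de_B)\in\CH_n(X^B)$$
be the {\it primitive diagonal}; we write $\eps_m$ if $B=\{1,\ldots,m\}$.
Expanding $\pi^{\otimes B}$ we see that $\eps_B-\de_B$ is a combination of standard
monomials having a singleton. For a standard monomial $M$ let $\wt M$ be the class
obtained by replacing each $\de_B$ with $|B|\ge2$ by $\eps_B$. Then $\wt M-M$ is a
combination of standard monomials with more singletons than $M$. Hence the classes
$M$ are independent modulo algebraic equivalence if and only if the classes $\wt M$
are.

In the rest of this section $K$ is an algebraically closed extension of $\CC$ of
finite transcendence degree $b$. We will apply the specialization map of \cite{F},
\S20.3, with a singular special fibre, so we recall why it respects algebraic
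equivalence.

\begin{lem}\label{sp-lem}
Let $S$ be a smooth curve over $K$ with a point $0$, and let $\YY\to S$ be a morphism
of finite type. If a cycle on the generic fibre becomes algebraically trivial over
$\overline{K(S)}$, then its specialization to $\YY_0$ is algebraically trivial.
\end{lem}

\begin{proof}
Specialization commutes with finite base change. So it suffices to treat a cycle
$\gamma_{t_1}-\gamma_{t_0}$, where $\gamma$ is a family of cycles parametrized by a
smooth projective geometrically connected curve $T$ over $K(S)$, and $t_0,t_1$ are
rational points. Let $\TT\to S$ be a regular projective model of $T$, and extend
$\gamma$ to $\YY\times_S\TT$. Since $\TT$ is a smooth surface, every point
$\tau\in\TT_0$ defines a Gysin pull-back $\gamma_\tau\in\CH(\YY_0)$. By functoriality
of Gysin maps, $\gamma_{t_i}$ specializes to $\gamma_{t_i(0)}$. The curve $\TT_0$ is
connected. Pulling $\gamma$ back to the normalizations of its components, we see that
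all the $\gamma_\tau$ are algebraically equivalent.
\end{proof}

For a smooth $K$-variety $Y$ we denote by $\Om^p_Y$ the sheaf of $p$-forms
{\it over $\CC$}, and we set $\Om^p_K=\Om^p_{K/\CC}$. There is an exact sequence of
vector bundles
\begin{equation}\label{om-eq}
0\to\Om^1_K\otimes_K\OO_Y\to\Om^1_Y\to\Om^1_{Y/K}\to0.
\end{equation}
If $V$ is smooth and projective of dimension $q$, then
$\Om_V^{b+q}=\Om^b_K\otimes\Om^q_{V/K}$, and Serre duality gives a trace
$\int_V:H^q(V,\Om_V^{b+q})\to\Om^b_K$. Let $Y$ be smooth and projective of any
dimension, and let $z\in H^q(Y,\Om_Y^{b+q})$. For a $q$-dimensional subvariety
$V\subset Y$ with a resolution $\nu:\wt V\to Y$ we set
$$\langle z,V\rangle=\int_{\wt V}\nu^*z,$$
and extend this to $q$-cycles by linearity. A generically finite pull-back multiplies
the trace by the degree, and $H^q$ vanishes on varieties of dimension $<q$. Hence
the definition does not depend on $\nu$, and
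$\langle z,f_*[V]\rangle=\int_Vf^*z$ for every morphism $f:V\to Y$ from a smooth
projective variety of dimension $q$.

\begin{lem}[cf.\ \cite{V2}]\label{crit-lem}
Assume that $\theta\cdot z=0$ in $H^q(Y,\Om_Y^{b+q+1})$ for all $\theta\in\Om^1_K$.
Then $\langle z,\cdot\rangle$ factors through $A_q(Y)$.
\end{lem}

\begin{proof}
By resolution of singularities, algebraically trivial cycles are spanned by cycles
$f_*D$ of the following form. We have a smooth projective variety $V$ of dimension
$q+1$, a morphism $f:V\to Y$, a surjection $\rho:V\to T$ onto a smooth projective
curve, and $D=\rho^*(t_1-t_0)$ is a divisor with smooth components.

Let $c_1(\cdot)\in H^1(V,\Om^1_V)$ be the Chern class defined by $\dlog$.
For a smooth divisor $E\subset V$ consider the residue sequence
$$0\to\Om_V^{b+q+1}\to\Om_V^{b+q+1}(E)\to\Om_E^{b+q}\to0.$$
It is the usual adjunction sequence tensored with $\Om^b_K$, so its coboundary is
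compatible with the traces. If $\varphi$ is a local equation of $E$, then the
restriction to $E$ of a form $\alpha$ lifts to $\dlog\varphi\wedge\alpha$. So the
coboundary sends $(f^*z)|_E$ to $c_1(E)\cdot f^*z$. Both statements hold up to signs
independent of $E$. Therefore
$$\langle z,f_*D\rangle=\pm\int_V\rho^*c_1(t_1-t_0)\cdot f^*z.$$
Since $t_1-t_0$ has degree zero, its class dies in $H^1(T,\Om^1_{T/K})$. By
\eqref{om-eq} it comes from $\Om^1_K\otimes H^1(T,\OO_T)$, so the integrand vanishes.
\end{proof}

\section{Covers branched along hyperplanes}\label{cover-sec}

Fix $r\ge1$ and put $e=n+r+1$. Choose $s_{ja}\in K$ for $1\le j\le r$, $0\le a\le n$,
such that $s_{1a}=s_{j0}=1$ and the other $n(r-1)$ elements are algebraically
independent over $\CC$. We call the latter the {\it parameters}. Set
$$\ell_j=\sum_{a=0}^ns_{ja}^ex_a,\qquad f=y^e-x_0\cdots x_n\,\ell_1\cdots\ell_r,$$
$$Z=\{f=0,\ y\ne0\}\subset\PP^{n+1}_K.$$
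Let $W\subset\PP^{e-1}_K$, with coordinates $u_0,\ldots,u_n,v_1,\ldots,v_r$, be given by
$$v_j^e=\sum_{a=0}^n(s_{ja}u_a)^e,\qquad 1\le j\le r.$$
This is the Kummer cover of $\PP^n$ branched along the $e$ hyperplanes $x_a=0$,
$\ell_j=0$ (see \cite{SXZ} for the Hodge theory of such covers). These hyperplanes are
in general position, so $W$ is a smooth connected complete intersection of
dimension $n$. On $W$ we write
$$x_a=u_a^e,\qquad \ell_j=v_j^e,\qquad y=u_0\cdots u_nv_1\cdots v_r.$$
The group $G=\mu_e^e/\mu_e$ acts on $W$ by rescaling the coordinates. Let $\psi$ be
the character by which it acts on $y$. The above formulas make
$W^\circ=\{y\ne0\}\subset W$ an \'etale Galois cover of $Z$ with group $\ker\psi$.

Consider the rational $n$-forms (over $\CC$)
$$\om_j=\frac{y}{v_j^e}\ \bigwedge_{a=1}^n\dlog\frac{s_{ja}u_a}{u_0},
\qquad 1\le j\le r.$$
The affine open sets $U_a=\{u_a\ne0\}$, $0\le a\le n$, cover $W$. Let
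$\eta\in H^n(W,\OO_W)$ be the class of the \v Cech cocycle
$$\xi=\frac{y^{n+1}}{x_0\cdots x_n}.$$

\begin{lem}\label{form-lem}
(i) The forms $\om_j$ are regular on $W$, and $G$ acts on them by $\psi$.

\noindent
(ii) The class $\eta$ is a basis of the $\psi^{-r}$-eigenspace of $H^n(W,\OO_W)$.

\noindent
(iii) One has $ds_{ja}\cdot\eta=0$ in $H^n(W,\Om^1_W)$ for all $j,a$.
\end{lem}

\begin{proof}
(i) Let $\Phi\subset\PP^{n+1}_\CC$ be the Fermat hypersurface
$z_0^e+\ldots+z_n^e=z_{n+1}^e$. By adjunction,
$$\frac{z_0\cdots z_n}{z_{n+1}^{e-1}}\bigwedge_{a=1}^n\dlog\frac{z_a}{z_0}$$
is a regular section of $\Om^n_\Phi(1-r)$. Pull it back under the morphism of
$\CC$-schemes $W\to\Phi$ given by $(s_{j0}u_0:\ldots:s_{jn}u_n:v_j)$, and multiply by
the section $\prod_{i\ne j}v_i$ of $\OO_W(r-1)$. The result is
$s_{j0}\cdots s_{jn}\,\om_j$. The assertion about $G$ is clear from the formula.

\noindent
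(ii) The homogeneous coordinate ring of $W$ is free over $K[x_0,\ldots,x_n]$, with a
basis formed by the monomials in $u,v$ with all exponents $<e$. We have
$\psi^{-r}=\psi^{n+1}$ and $n+1<e$. So the $\psi^{-r}$-part of the \v Cech complex of
$\OO_W$ is $y^{n+1}$ times the \v Cech complex of $\OO_{\PP^n}(-n-1)$. Its $n$-th
cohomology has the basis $1/(x_0\cdots x_n)$.

\noindent
(iii) Put $w_{ja}=s_{ja}^ex_a/\ell_j$. The form $\dlog w_{ja}$ has only simple poles,
along $u_av_j=0$, so $y\dlog w_{ja}$ is a regular section of $\Om^1_W(e)$. In
particular, $\xi\dlog w_{ja}$ is an $n$-cocycle with values in $\Om^1_W$.
Differentiating the identity $\sum_cw_{jc}=1$ we get
$$\xi\dlog w_{ja}=-\sum_{c\ne a}\frac{w_{jc}}{w_{ja}}\,\xi\dlog w_{jc}
=-\sum_{c\ne a}\frac{s_{jc}^e}{s_{ja}^e}\cdot
\frac{y^n}{x_a\prod_{i\ne c}x_i}\cdot y\dlog w_{jc}.$$
The term with index $c$ is regular on $\bigcap_{i\ne c}U_i$. Hence $\xi\dlog w_{ja}$ is
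a coboundary. Since $s_{ja}^e=w_{ja}w_{10}/(w_{j0}w_{1a})$, so is $\xi\dlog s_{ja}$.
\end{proof}

Now let $m_1,\ldots,m_k\ge2$. We carry out this construction $k$ times, with
$r=m_i-1$ and with independent sets of parameters, and we take for $K$ the algebraic
closure of the field generated over $\CC$ by all the parameters. Thus
$b=n\sum_i(m_i-2)$. The resulting objects are denoted by $f_i$, $Z_i$, $W_i$,
$\psi_i$, $\om_{i,j}$, $\eta_i$. Put
$$\mathbf Z=Z_1^{m_1}\times\ldots\times Z_k^{m_k},\qquad
\mathbf W=W_1^{m_1}\times\ldots\times W_k^{m_k}.$$
In each of the $k$ groups of factors we call the last factor {\it marked}.

\begin{prop}\label{key-prop}
There is a $\Q$-linear map $\lambda:A_{nk}(\mathbf Z)\to\Om^b_K$ such that

\noindent
(i) $\lambda$ is nonzero on the product of the small diagonals of the $Z_i^{m_i}$;

\noindent
(ii) $\lambda(\alpha'\times\alpha'')=0$ whenever $\alpha'$ is a cycle on the product of
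a nonempty set of unmarked factors and $\alpha''$ is a cycle on the product of the
remaining ones.
\end{prop}

\begin{proof}
Let $z$ be the exterior product over $i=1,\ldots,k$ of the classes
$$\om_{i,1}\boxtimes\ldots\boxtimes\om_{i,m_i-1}\boxtimes\eta_i.$$
Since $n\sum_i(m_i-1)=b+nk$, we have $z\in H^{nk}(\mathbf W,\Om_{\mathbf W}^{b+nk})$.
Put $\bar\eta=\eta_1\boxtimes\ldots\boxtimes\eta_k$. The differentials of the
parameters span $\Om^1_K$, so Lemma \ref{form-lem}(iii) gives
\begin{equation}\label{kill-eq}
\Om^1_K\cdot\bar\eta=0.
\end{equation}
By Lemma \ref{crit-lem}, $\langle z,\cdot\rangle$ is defined on $A_{nk}(\mathbf W)$.

Let $\mathbf W^\circ=\prod_i(W_i^\circ)^{m_i}$, and let $V$ be a subvariety of its
complement. Some coordinate of some factor $W_i$ vanishes on $V$. Multiplying this
coordinate by a primitive root of unity $\zeta$ of order $n+m_i$, we get an
automorphism of $\mathbf W$ that is the identity on $V$. It multiplies $z$ by $\zeta$
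or by $\zeta^{n+1}$, and neither is equal to $1$. Hence $\langle z,V\rangle=0$.
By the localization sequence (\cite{F}, Example 10.3.4), $\langle z,\cdot\rangle$
descends to $A_{nk}(\mathbf W^\circ)$. We define $\lambda$ as its composition with the
pull-back under the \'etale cover $\mathbf W^\circ\to\mathbf Z$.

\noindent
(i) The preimage of the product of the small diagonals is a union of translates of
$D\cap\mathbf W^\circ$ under the covering group, where $D=W_1\times\ldots\times W_k$
is embedded diagonally. This group fixes $z$, so it suffices to show that
$\int_D\om\cdot\bar\eta\ne0$, where $\om$ is the product of all the $\om_{i,j}$.
The $b+nk$ functions $s_{ja}u_a/u_0$ with $a\ge1$, taken for all $i$, form a
transcendence basis of $K(D)$ over $\CC$. Therefore $\om$ is a nonzero section of
$\Om^b_K\otimes\Om^{nk}_{D/K}$. It is an eigenvector with the character
$(\psi_1^{m_1-1},\ldots,\psi_k^{m_k-1})$. By Lemma \ref{form-lem}(ii) and the
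K\"unneth formula, $\bar\eta$ spans the eigenspace of $H^{nk}(D,\OO_D)$ with the
inverse character. The assertion follows from Serre duality.

\noindent
(ii) It suffices to show that $\int_{V'\times V''}z=0$, where $V'$ and $V''$ are smooth
projective varieties mapping to the two partial products of $\mathbf W$, and
$\dim V'+\dim V''=nk$. The factor $\bar\eta$ of $z$ is pulled back from
$H^{nk}(V'',\OO_{V''})$, so it vanishes unless $V'$ is a point. In that case the
forms $\om_{i,j}$ placed on the factors of $V'$ restrict to elements of $\Om^n_K$, and
the integrand is zero by \eqref{kill-eq}.
\end{proof}

\section{Proof of Theorem \ref{main-thm}}\label{main-sec}

\begin{prop}\label{coef-prop}
Let $X$ be very general, let $m\le d-n$, and let $P$ be a partition of
$\{1,\ldots,m\}$ without singletons. If a linear combination of standard monomials is
algebraically trivial, then the coefficient of $\de_P$ in it is zero.
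\end{prop}

\begin{proof}
Let $B_1,\ldots,B_k$ be the blocks of $P$, and let $m_i=|B_i|$. We can assume that the
combination has pure dimension $nk$. Take $K$, $f_i$ and $Z_i$ as in Proposition
\ref{key-prop}. Put $\sigma_i=m_1+\ldots+m_i$, $\sigma_0=0$, and consider the forms
of degree $d$
$$g_i=x_0^{\sigma_{i-1}}\,x_1^{m-\sigma_i}\,y^{d-n-m}\,f_i.$$
For a monomial $\mu$ in $x_0,\ldots,x_n,y$ set
$\phi(\mu)=\deg_{x_0}\mu-\deg_{x_1}\mu$. The monomials of $f_i$ satisfy
$|\phi|\le m_i-1$. So, with $\tau_i=2\sigma_i-m$, we have
\begin{equation}\label{int-eq}
\tau_{i-1}<\phi(\mu)<\tau_i\quad\text{for every monomial $\mu$ of $g_i$.}
\end{equation}
Set $c_i(\mu)=\sum_{1\le l<i}(\phi(\mu)-\tau_l)$. From \eqref{int-eq} we get
\begin{equation}\label{conv-eq}
c_j(\mu)>c_i(\mu)\quad\text{if $\mu$ is a monomial of $g_j$ and $i\ne j$.}
\end{equation}
Let $\Theta_i$ be the linear operator on forms of degree $d$ over $K(t)$ that
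multiplies each monomial $\mu$ by $t^{c_i(\mu)}$. Up to a scalar factor it is the
substitution $x_0\mapsto t^{i-1}x_0$, $x_1\mapsto t^{1-i}x_1$. Choose a form $g$ of
degree $d$ whose coefficients are complex numbers algebraically independent over $\Q$,
and an integer $N$ greater than $c_i(\mu)$ for all $i$ and all $\mu$ of degree $d$. Put
$$F=\Theta_1g_1+\ldots+\Theta_kg_k+t^Ng.$$

The form $t^{-N}F$ takes the value $g$ at $t=\infty$, so its coefficients are
algebraically independent over $\Q$. Hence there is an isomorphism of fields
$\overline{K(t)}\simeq\CC$ that carries $t^{-N}F$ to an equation of $X$. It respects
algebraic equivalence and the standard monomials. So we can replace $X$ by the
hypersurface $F=0$ over $K(t)$, and assume that our combination is algebraically
trivial over $\overline{K(t)}$.

By \eqref{conv-eq}, the form $\Theta_i^{-1}F$ has coefficients in $K[t]$ and reduces to
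$g_i$ at $t=0$. It defines a flat model $\XX_i$ of $X$ near $t=0$. The open subset
$x_0x_1y\ne0$ of the special fibre of $\XX_i$ is the reduced scheme $Z_i$. As a model
of $X^m$ we take the fibre product
$$\YY=\XX_1^{B_1}\times\ldots\times\XX_k^{B_k}$$
over the $t$-line. We specialize our combination to $\YY_0$, restrict it to the open
subset $\mathbf Z\subset\YY_0$, and apply $\lambda$. By Lemma \ref{sp-lem} the result
is zero. Let us compute the contribution of a standard monomial with partition $P'$.

Suppose first that a block of $P'$ meets both $B_i$ and $B_j$, where $i<j$.
The function $x_0/y$ of the model $\XX_j$ is $t^{j-i}$ times the function $x_0/y$ of
the model $\XX_i$. Thus, on the closure in $\YY$ of the corresponding diagonal, two
functions that are invertible near $\mathbf Z$ have ratio $t^{j-i}$. So this closure
does not meet $\mathbf Z$, and the contribution is zero.

Otherwise $P'$ refines $P$. If $P'\ne P$, then $P'$ has more than $k$ blocks, so one of
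them contains no marked index. The monomial is the exterior product of a cycle on
the factors in this block and a cycle on the other factors. Specialization preserves
exterior products, so the contribution is zero by Proposition \ref{key-prop}(ii).

The only standard monomial with $P'=P$ is $\de_P$. It gives the product of the small
diagonals of the $Z_i^{m_i}$, on which $\lambda$ is nonzero by Proposition
\ref{key-prop}(i). Hence its coefficient vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
We saw in section \ref{prelim-sec} that \eqref{rel-eq} reduces every monomial to
standard ones, and that it suffices to prove the independence of the classes $\wt M$.
Each $\wt M$ is fixed by the tensor product of the projectors $\pi_{a_j}$ at its
singletons and $\pi$ at the other indices. Distinct tensor products of this kind are
orthogonal. So we only have to consider relations in which the set of singletons and
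the exponents $a_j$ are the same for all terms. Multiplying by $\prod h_j^{n-a_j}$ and
pushing forward along the singleton factors, we get a relation
$$\sum_Pc_P\prod_{B\in P}\eps_B=0$$
modulo algebraic equivalence on $X^{m'}$, where $m'\le m$ and $P$ runs over the
partitions without singletons. The term indexed by $P$ is $c_P\de_P$ plus a
combination of standard monomials having a singleton. By Proposition \ref{coef-prop}
all the $c_P$ vanish.
\end{proof}

\begin{proof}[Proof of Corollary \ref{griff-cor}]
The cohomology class of $\eps_B$ has degree $2n(|B|-1)$ and lies in
$H^n_{\rm prim}(X)^{\otimes B}\subset H^{n|B|}(X^B)$. So it is zero for $|B|\ge3$.
Thus the classes $\wt M$ with a block of size $\ge3$ are homologically trivial, and
they are independent modulo algebraic equivalence.
\end{proof}

\section{Modified diagonals}\label{van-sec}

The following relation is obtained by the method of collinear points of Voisin
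\cite{V1} and Fu \cite{Fu}. We include a proof because we need it in a slightly
different form.

\begin{prop}\label{van-prop}
Let $X$ be any smooth hypersurface, and let $\max(n,d-n)<m\le d+1$. Then $\eps_m=0$ in
$\CH_n(X^m)$.
\end{prop}

\begin{proof}
Let $\Gr$ be the Grassmannian of lines in $\PP^{n+1}$, of dimension $2n$, with
Pl\"ucker class $\sigma$. Let $L\to\Gr$ be the universal line, and let $L^N$ be its
fibre power, where $N=d+1$. It parametrizes lines with points $p_1,\ldots,p_N$, and we
have the map $\ev:L^N\to(\PP^{n+1})^N$. Consider the Cartier divisors
$S_i=\{p_i\in X\}$ and $D_{ij}=\{p_i=p_j\}$, and the refined product
$$\alpha=\prod_{i=1}^N\Bigl(S_i-\sum_{j<i}D_{ij}\Bigr)\in\CH_{2n}(\ev^{-1}(X^N)).$$

The equation of $X$ is a section of the bundle $E$ on $\Gr$ with fibres
$H^0(l,\OO(d))$. Its localized top Chern class $\beta$ is a class of dimension $2n-N$
on the scheme of lines in $X$. The pull-back of $E$ to $L^N$ is filtered by the
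subbundles $E_i$ of forms vanishing on $p_1+\ldots+p_i$. We have $E_N=0$ and
$E_{i-1}/E_i=\OO(S_i-\sum_{j<i}D_{ij})$. On the zero scheme of our section in
$E/E_{i-1}$ we get a section of $E_{i-1}/E_i$, which agrees with the canonical rational
section away from the $D_{ij}$. By functoriality of Gysin maps (\cite{F}, Theorem 6.5),
$\alpha$ is the image of the flat pull-back of $\beta$. Put $c=n+m-N\ge0$. Then
$\sigma^c\beta$ has dimension $n-m<0$, and so $\sigma^c\alpha=0$.

Let $\iota:L^m\to L^N$ be the embedding $p_m=p_{m+1}=\ldots=p_N$. We have
\begin{equation}\label{zero-eq}
\ev_*(\sigma^c\cdot\iota^!\alpha)=0\quad\text{in }\CH_n(X^m).
\end{equation}
On the other hand, expanding the product gives
$$\alpha=\sum_P\ \prod_{B\in P}(-1)^{|B|-1}(|B|-1)!\,S_{\min B}\cdot[L^P],$$
where $P$ runs over the partitions of $\{1,\ldots,N\}$ and $L^P\subset L^N$ is the
corresponding diagonal. We have $\iota^{-1}(L^P)=L^{P'}$ for a partition $P'$ of
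$\{1,\ldots,m\}$. Each block of $P'$ carries at least one of the divisors $S_{\min B}$,
and every further one acts as $d\cdot h$. By the projection formula, the contribution
of $P$ to \eqref{zero-eq} comes from the restriction to $X^{P'}$ of a class on
$(\PP^{n+1})^{P'}$. So it is $\de_{P'}$ times a polynomial in the $h_i$, homogeneous of
degree $n(|P'|-1)$.

If $|P'|\ge2$, this contribution is killed by $\pi^{\otimes m}$, by \eqref{poly-eq}.
If $|P'|=1$ and $|P|\ge2$, the polynomial has degree zero and is divisible by $h$, so it
vanishes. Finally, let $|P|=1$. The excess intersection formula gives
$\iota^![L]=c_1(T_{L/\Gr})^{N-m}=(2h-\sigma)^{N-m}$. The fibres of $L\to\PP^{n+1}$ are
projective spaces of dimension $n=c+N-m$, on which $\sigma$ is the hyperplane class.
So this contribution is $\pm d!\,\de_m$. Applying $\pi^{\otimes m}$ to \eqref{zero-eq}
we obtain $\eps_m=0$.
\end{proof}

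\begin{proof}[Proof of Theorem \ref{diag-thm}]
(i) The class $\Ga^m(X)$ is a combination of standard monomials in which $\de_m$ has
coefficient $1$. So for $m\le d-n$ it is algebraically nontrivial by Theorem
\ref{main-thm}. For $m\le n$ its intersection number with
$h_1^{n-m+1}h_2\cdots h_m$ is $d\ne0$.

Now let $m>n$. We have
$$\Ga^m(X)=(\De_X-\pi_n)^{\otimes m}(\de_m)=
(\pi+\pi_0+\ldots+\pi_{n-1})^{\otimes m}(\de_m).$$
Consider the term in which $\pi$ is applied to the factors in $B$ and $\pi_{a_j}$ to the
factors $j\notin B$, and put $a=\sum_{j\notin B}(n-a_j)\ge m-|B|$. If $B=\emptyset$,
this term vanishes because $h^a=0$. If $B$ is nonempty and proper, it contains the
factor $\pi^{\otimes B}(\de_Bh_i^a)$ with $i\in B$, which vanishes by \eqref{poly-eq}.
Thus $\Ga^m(X)=\eps_m$.

Put $m_0=\max(n,d-n)+1$. If $d\ge n$, then $m_0\le d+1$, and $\Ga^{m_0}(X)=0$ by
Proposition \ref{van-prop}. If $d<n$, then $X$ is Fano, hence rationally connected,
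and $m_0=n+1$. For a rationally connected variety of dimension $n$ one has
$\Ga^{n+1}=0$ by \cite{V3}, Corollary 3.2. Finally, $\Ga^m(X)=0$ implies
$\Ga^{m+1}(X)=0$ (see \cite{OG}, and \cite{V3}, Theorem 1.2(ii)).

\noindent
(ii) The smooth members of $|\OO_Y(d)|$ for which $\Ga^m$ is algebraically trivial
form a countable union of closed subsets. So it suffices to find one smooth member for
which it is not. Choose a finite linear projection $p:Y\to\PP^{n+1}$ and a very general
hypersurface $X$ of degree $d$ such that $X'=p^{-1}(X)$ is smooth. Modulo algebraic
equivalence, the push-forward of $\Ga^m(X')$ to $X^m$ is $\deg(p)\cdot\Ga^m(X)$, which
is nonzero by (i).
\end{proof}

\end{document}
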